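# Polychromatic colorings for homothets of convex polygons: a linear bound and a converse

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every convex polygon $P$ there is a constant $\alpha_P$ such that every finite planar point set can be $k$-colored so that each homothet of $P$ containing at least $\alpha_Pk$ of the points contains all $k$ colors. The existence of any finite threshold was an open conjecture, even for $k=2$. We also show that polygons are the only planar convex bodies with a finite threshold. The same method gives the exact threshold $2k-1$ for decomposing coverings by bottomless rectangles.

## 1. Introduction

A *homothet* of a planar convex body $C$ is a set $z+\lambda C$ with $\lambda>0$. Let $m_k(C)$ be the least $m$ such that every finite $S\subset\mathbb R^2$ has a $k$-coloring in which each homothet of $C$ containing at least $m$ points of $S$ contains all $k$ colors. Put $m_k(C)=\infty$ if there is no such $m$. Clearly $m_k(C)\ge k$.

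### Previous results

For *translates*, this coloring problem is equivalent to Pach's problem of decomposing multiple coverings. Aloupis, Cardinal, Collette, Langerman, Orden and Ramos [3] proved a threshold linear in $k$ for translates of centrally symmetric convex polygons. Gibson and Varadarajan [8] extended this to translates of all convex polygons.

Much less was known for homothets (see the survey [6]).

- For triangles, Keszegh and Pálvölgyi [9] proved $m_2\le 9$, and the best general bound was $m_k=O(k^{4.09})$.
- For parallelograms, Ackerman, Keszegh and Vizer [2] proved $m_2\le215$ and $m_k=O(k^{8.75})$.
- For other convex polygons, even the finiteness of $m_2$ was open. Keszegh and Pálvölgyi [10] proved the weaker statement that three colors suffice to avoid monochromatic homothets with many points.
- For disks, $m_2=\infty$ by a construction of Pach, Tardos and Tóth [13]. This extends to bodies satisfying certain smoothness or strict convexity conditions; see [6, Section 6].

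The conjecture that $m_k(P)<\infty$ for every convex polygon $P$ goes back to [2] and is stated as Conjecture 1 in [1]. Linear growth in $k$ was also conjectured; see [10].

### New results

We prove both conjectures.

**Theorem 1.** *For every convex polygon $P$ there is a constant $\alpha_P$ such that $m_k(P)\le\alpha_Pk$ for all $k$.*

**Theorem 2.** *If a planar convex body $C$ is not a polygon, then $m_2(C)=\infty$. If $m\ge2$ and $C$ is a convex polygon with at least $1+m+\dots+m^{m-1}$ sides, then $m_2(C)>m$.*

Together these classify all planar convex bodies: **$m_k(C)=\Theta(k)$ if $C$ is a polygon, and $m_k(C)=\infty$ for all $k\ge2$ otherwise.**

By compactness, Theorem 1 extends to locally finite sets. Since $z\in p+\lambda P$ if and only if $p\in z-\lambda P$, applying it to $-P$ gives the following.

**Corollary.** *For every convex polygon $P$ there is a constant $\alpha$ with the following property. Every locally finite $S\subset\mathbb R^2$ has a partition $S_1,\dots,S_k$ such that, for every $\lambda>0$, each point covered at least $\alpha k$ times by $\{p+\lambda P:p\in S\}$ is covered by each of the $k$ families $\{p+\lambda P:p\in S_i\}$.*

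For one fixed $\lambda$, this is the decomposition theorem of [3, 8]. Here a single partition works for all $\lambda$. In the sensor model of [3], one schedule serves all values of the common sensing range.

A *bottomless rectangle* is a set $[l,r]\times(-\infty,b]$.

**Theorem 3.** *Every finite family of bottomless rectangles can be $k$-colored so that each point lying in at least $2k-1$ of them is covered by all $k$ colors.*

The previous upper bound was $O(k^{5.09})$; see Cardinal, Knauer, Micek, Pálvölgyi, Ueckerdt and Varadarajan [5]. They proved the lower bound $2k-1$, so Theorem 3 is exact.

### Method

Section 2 gives a coloring lemma for ordered hypergraphs. To apply it, we choose a *test set* of $\Theta(k)$ points inside each homothet that has many points, and we order these sets from large scale to small.

Several ingredients have precedents. Minimal hitting sets were used for polychromatic coloring in [8, 15]. Our lemma maintains all $k$ of them at once and lets points change color. Localization by a grid goes back to Pach [12]. Setting aside some points of each wedge is in the spirit of [8]. The sweep in Lemma 6 adapts the idea in [4] of choosing a point from the middle of a long gap.

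## 2. A coloring lemma

A family $\mathcal K$ of sets *isolates* a set $X$ if for every $p\in X$ there is $K\in\mathcal K$ with $K\cap X=\{p\}$. In that case it also isolates every subset of $X$.

**Lemma 4.** *Let $K_1,K_2,\dots$ be a finite sequence of subsets of a finite set $S$, and let $t,k\ge1$ be integers. Suppose that for every $l$:*

- *$|K_l|>t(k-1)$;*
- *every subset of $K_l$ isolated by $\{K_1,\dots,K_{l-1}\}$ has at most $t$ elements.*

*Then $S$ has a $k$-coloring in which every $K_l$ contains all $k$ colors.*

*Proof.* We show by induction on $l$ that there are pairwise disjoint sets $U_1,\dots,U_k\subseteq S$, each meeting all of $K_1,\dots,K_l$. For $l=0$, take empty sets.

Given such sets for $l-1$, delete elements until each $U_c$ is an inclusion-minimal set meeting $K_1,\dots,K_{l-1}$. By minimality, $\{K_1,\dots,K_{l-1}\}$ isolates $U_c$. Hence $|U_c\cap K_l|\le t$.

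Suppose that $r\ge1$ of the sets $U_c$ miss $K_l$. The number of elements of $K_l$ outside $U_1\cup\dots\cup U_k$ is at least
$$t(k-1)+1-t(k-r)=t(r-1)+1\ge r.$$
Add a different one of these elements to each of the $r$ sets. This completes the induction.

At the end, give $U_c$ color $c$ and color the remaining elements arbitrarily. ∎

*Proof of Theorem 3.* For a point $q$, let $K(q)$ be the set of rectangles containing it. Choose one point $q$ for each distinct set $K(q)$ of size at least $2k-1$, and order these sets by nondecreasing height of $q$.

Take three rectangles in $K(q)$. Their horizontal projections are intervals with a common point, so one of these intervals lies in the union of the other two. Thus every point of the corresponding rectangle that is not higher than $q$ lies in one of the other two rectangles. So the earlier sets do not isolate the triple, and Lemma 4 applies with $t=2$. ∎

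## 3. Proof of Theorem 1

### 3.1 Notation

Let $P$ have $n$ sides, and let $u_1,\dots,u_n$ be the linear functionals given by their outer unit normals. We write $|q|$ for the Euclidean norm. All constants depend only on $P$.

Fix a finite set $S$. We may assume that each $u_j$ is injective on $S$. Indeed, each subset cut out by a homothet is also cut out by a slightly larger homothet with no point of $S$ on its boundary. All these subsets therefore survive a small perturbation of $S$.

Call a nonempty set $K\subseteq S$ *saturated* if it contains every $q\in S$ that satisfies $u_j(q)\le\max_Ku_j$ for all $j$. Any nonempty intersection of $S$ with half-planes of the forms $\{u_j\le\gamma\}$ and $\{u_j<\gamma\}$ is saturated.

**Frames.** A *frame* is an ordered pair $(x,y)$ of the functionals belonging to two adjacent sides. There are $2n$ frames, and we use them as coordinate systems. In a given frame, put
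$$\square(v,r)=\{q:\ 0\le x(v)-x(q)\le r,\ \ 0\le y(v)-y(q)\le r\}.$$

If $u_j=\alpha x+\beta y$, then
$$\alpha\text{ and }\beta\text{ are not both positive.}\tag{1}$$
Otherwise $u_j$ would attain its maximum over $P$ only at a vertex. Fix $\varepsilon\in(0,1/2]$ such that, in every frame,
$$\varepsilon|\beta|\le(1-\varepsilon)|\alpha|\quad\text{whenever }u_j=\alpha x+\beta y\text{ with }\alpha,\beta<0.\tag{2}$$

Fix an integer $D\ge2$ with two properties:

- $|q|\le D\max(|x(q)|,|y(q)|)$ for every $q$ and every frame;
- $|q|\le D$ whenever $u_j(q)\le2$ for all $j$.

**Scales and cells.** A *scale* is a number $\sigma=2^i$ with $i\in\mathbb Z$. Two points lie in the same *$\sigma$-cell* if they have the same value of $\lfloor u_j/\sigma\rfloor$ for every $j$. Put
$$B_\sigma(v)=\{q:\ \lfloor u_j(q)/\sigma\rfloor\le\lfloor u_j(v)/\sigma\rfloor+1\text{ for all }j\}.$$
The following facts are immediate.

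- $B_\sigma(v)$ is an intersection of half-planes $\{u_j<\gamma_j\}$.
- It contains the closed disk of radius $\sigma$ about $v$, and lies in the closed disk of radius $D\sigma$ about $v$.
- It is a union of $\sigma'$-cells for every scale $\sigma'\le\sigma$.
- It consists of at most $(2D+2)^n$ cells of scale $\sigma$.

**Side tests.** Let $s$ be a positive integer, to be chosen at the end. No constant will depend on $s$. A *side test* of scale $\sigma$ and type $j$ is a set
$$S\cap B_\sigma(v)\cap\{u_j\le\gamma\}$$
with exactly $s$ elements.

### 3.2 Homothets containing no side test

If a homothet has many points but contains no side test, then its points are spread over many scales near a vertex. Put $\Lambda=\max(12D^2,\,2/\varepsilon)$.

**Lemma 5.** *There are a constant $A$ and a positive even integer constant $L$ such that the following holds with $h=Ls$. Let $Q$ be a homothet of $P$ that contains at least $As$ points of $S$ but no side test. Then there are a vertex $v$ of $Q$, a frame $(x,y)$ belonging to the two sides at $v$, a number $\rho>0$, and $h$-element sets $N,M,F\subseteq S\cap\square(v,\rho)$ such that:*

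*(a) $\square(v,\rho)\subseteq Q$ and $|S\cap\square(v,\rho)|\le20h$;*

*(b) on $N\cup M\cup F$, the function $\delta(q)=\max\bigl(x(v)-x(q),\,y(v)-y(q)\bigr)$ equals $x(v)-x(q)$;*

*(c) $\Lambda\max_N\delta<\min_M\delta$, $\quad\Lambda\max_M\delta<\min_F\delta$, $\quad\Lambda\max_F\delta<\rho$.*

The letters $N,M,F$ stand for near, middle and far.

*Proof.* Write $Q=z+\lambda P$, and let $d(p)$ be the distance from $p$ to the nearest vertex of $Q$. There is a constant $\eta>0$ such that:

(i) for $p\in Q$, at most one side line of $Q$ is at distance less than $\eta\,d(p)$ from $p$;

(ii) for each vertex $v$, in a frame at $v$, the set $\square(v,\eta\lambda)$ lies in $Q$, and $d(p)=|p-v|$ on it.

Both statements are invariant under homothety, and (ii) is clear for small $\eta$. For (i), consider the larger of the distances from $p$ to two side lines. For adjacent sides it is at least $d(p)/D$. For nonadjacent sides it has a positive minimum on the polygon, while $d$ is bounded there.

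Let $r>0$, and let $p\in Q$ have $d(p)\ge r$. Choose a scale $\sigma$ with $\eta r/(2D)\le\sigma<\eta r/D$. By (i),
$$Q\cap B_\sigma(p)=B_\sigma(p)\cap\{u_j\le\gamma\}$$
for some $j$ and $\gamma$. This set has fewer than $s$ points of $S$, since otherwise decreasing $\gamma$ would give a side test inside $Q$. Thus every subset of $\{p\in Q:d(p)\ge r\}$ of diameter at most $\eta r/(2D)$ has fewer than $s$ points of $S$.

The disks of radius $\mu r$ about the $n$ vertices can be cut into a bounded number of pieces of that diameter. Hence
$$|\{p\in S\cap Q:\ r\le d(p)\le\mu r\}|\le\Gamma(\mu)\,s,\tag{3}$$
where $\Gamma(\mu)$ depends only on $P$ and $\mu$.

Choose a positive even integer $L\ge\Gamma(D\Lambda)$, and put $A=\Gamma(\operatorname{diam}(P)/\eta)+20nL$. A point of $Q$ outside all the sets $\square(v,\eta\lambda)$ has $\eta\lambda\le d(p)\le\lambda\operatorname{diam}(P)$. So by (3), some $\square(v,\eta\lambda)$ contains at least $20h$ points of $S$.

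List these points as $q_1,q_2,\dots$ by nondecreasing $\delta$. On them we have $\delta\le d\le D\delta$. Whenever $q_{i+h}$ exists,
$$\delta(q_{i+h})>\Lambda\,\delta(q_i).\tag{4}$$
This is trivial if $q_i=v$. Otherwise, a failure of (4) would give $h+1$ points contradicting (3) with $r=\delta(q_i)$ and $\mu=D\Lambda$.

Put $\rho=\delta(q_{19h})$. Then (a) follows from (ii) and (4).

Split $q_1,\dots,q_{18h}$ into consecutive groups $G_1,\dots,G_9$ of size $2h$. In each group, one of the two coordinates attains the maximum defining $\delta$ for at least $h$ points. The same coordinate does so in three of the groups $G_1,G_3,G_5,G_7,G_9$. Interchanging $x$ and $y$ if necessary, assume that it is $x$. Take $h$ such points from each of these three groups, in order, as $N$, $M$ and $F$. Then (b) holds, and (c) follows from (4). ∎

### 3.3 Markers

We will cut off the near set $N$ by moving one side of the homothet inward. Different homothets must be cut in a coordinated way, so we make the cuts through a sparse set of auxiliary points.

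Fix a frame. A *request* is a triple $(v,r,M)$, where $M\subseteq S\cap\square(v,r)$, $|M|=h$, and
$$y(v)-y(q)\le2\bigl(x(v)-x(q)\bigr)\quad\text{for all }q\in M.\tag{5}$$
Put $T=41^2$.

**Lemma 6.** *For any finite set of requests there is a finite set $Z\subset\mathbb R^2$ of* markers *such that:*

*(a) $\square(v,2r)$ contains a marker for every request $(v,r,M)$;*

*(b) for every point $v$ and every $\rho>0$, if $|S\cap\square(v,3\rho)|\le20h$, then $|Z\cap\square(v,\rho)|\le T$.*

*Proof.* Process the requests by nondecreasing $y(v)$. If $\square(v,2r)$ already contains a marker, do nothing. Otherwise add a marker $c$ with $y(c)=y(v)$, choosing $x(c)$ to separate $M$ strictly into a left half $M^-$ and a right half $M^+$. Then $c\in\square(v,r)$. This gives (a).

For (b), let $c_1,\dots,c_m$ be the markers in $\square(v,\rho)$, in order of creation. Let $(v_i,r_i,M_i)$ be the request that created $c_i$, and put $Y=S\cap\square(v,3\rho)$. For $j<i$ we have $y(c_j)\le y(v_i)$ and $c_j\notin\square(v_i,2r_i)$. So one of two cases occurs.

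*Case 1: $x(c_j)>x(v_i)$.* Then $M_i^+\cap M_j^+=\emptyset$. Every $q\in M_i^+$ satisfies
$$x(v)-\rho\le x(c_i)<x(q)\le x(v_i)<x(c_j)\le x(v).$$
By (5), it also satisfies $0\le y(c_i)-y(q)\le2\rho$. Hence $M_i^+\subseteq Y$.

*Case 2: $x(c_j)<x(v_i)-2r_i$ or $y(c_j)<y(v_i)-2r_i$.* The points of $M_j^-$ are coordinatewise at most $c_j$, so $M_i^-\cap M_j^-=\emptyset$. The points $c_i$ and $c_j$ differ by more than $r_i$ in some coordinate, so $r_i<\rho$. Hence $M_i^-\subseteq\square(c_i,r_i)\subseteq\square(v,2\rho)$, and $M_i^-\subseteq Y$.

Take a set $E$ of $h/2$ new symbols. Put $E_i^{\pm}=M_i^{\pm}$ if $M_i^{\pm}\subseteq Y$, and $E_i^{\pm}=E$ otherwise. In Case 1, $E_i^+\cap E_j^+=\emptyset$. In Case 2, $E_i^-\cap E_j^-=\emptyset$. So the products $E_i^-\times E_i^+$ are pairwise disjoint subsets of $(Y\cup E)^2$. Therefore $m(h/2)^2\le(20h+h/2)^2$, that is, $m\le41^2$. ∎

### 3.4 Choosing the tests

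For each subset of $S$ of size at least $As$ that is cut out by a homothet, fix one such homothet $Q$. If $Q$ contains a side test, choose one.

Otherwise apply Lemma 5 to $Q$. Write $v=(a,b)$ in the resulting frame, and let $r_N,r_M,r_F$ be the maxima of $\delta$ on $N,M,F$. Put
$$e=\Lambda r_N/2>0,\qquad v'=(a-e,\,b).$$
For $q\in M$ we have $\delta(q)>2e$, so
$$\delta(q)/2<x(v')-x(q)\le r_M,\qquad 0\le y(v')-y(q)\le\delta(q).$$
Thus $(v',r_M,M)$ is a request.

For each frame, apply Lemma 6 once, to all the requests arising in that frame. For our homothet $Q$, pick a marker $c\in\square(v',2r_M)$ and put $w=x(c)$. Then
$$e\le a-w\le e+2r_M\le3r_M<\min_F\delta.\tag{6}$$
Let $\sigma$ be the scale with $Dr_F\le\sigma<2Dr_F$. The *corner test* of $Q$ is
$$K=S\cap B_\sigma(v)\cap\{x\le w,\ y\le b\}.$$
Its scale is $\sigma$ and its type is the frame. It has the following properties.

- **(C1)** $K\subseteq\square(v,D\sigma)\subseteq Q$ and $h\le|K|\le20h$.
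- **(C2)** $\square(v,2D\sigma)$ contains at most $20h$ points of $S$ and at most $T$ markers of this frame.
- **(C3)** The marker $c$ lies in $\square(v,\sigma)$, and $x(c)=w<a$.
- **(C4)** The $h$ points of $N$ lie in $\square\bigl(v,\varepsilon(a-w)\bigr)$.

To check these, note that $6D\sigma<12D^2r_F<\rho$. With Lemmas 5(a) and 6(b), this gives (C2) and all of (C1) except the lower bound. The points of $F$ are within distance $Dr_F\le\sigma$ of $v$, so $F\subseteq K$ by (6). This gives the lower bound. Property (C3) follows from (6) and $3r_M<r_F\le\sigma$. Property (C4) follows from $r_N=2e/\Lambda\le\varepsilon(a-w)$.

Now every homothet with at least $As$ points of $S$ contains a chosen test. Every chosen test is saturated and has between $s$ and $20h$ points.

### 3.5 Corner tests isolate few points

The next lemma is the main geometric step. If many corner tests isolate points of a saturated set, then most of the near points that were cut off from them also lie in that set.

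**Lemma 7.** *Let $K_0\subseteq S$ be saturated, with $|K_0|\le20h$. Let $X\subseteq K_0$ lie in one $\sigma_0$-cell. Suppose that $X$ is isolated by corner tests of a single type, all of scale at least $\sigma_0$. Then*
$$|X|\le t_1:=41(2T+1)+1.$$

*Proof.* Work in the common frame. Write $X=\{p_1,\dots,p_m\}$, where $p_i=(x_i,y_i)$ and $x_1>\dots>x_m$. Let $K_i$ be one of the given corner tests with $K_i\cap X=\{p_i\}$. Denote its data by $v_i=(a_i,b_i)$, $\sigma_i$, $c_i$, $w_i$ and $N_i$.

The set $B_{\sigma_i}(v_i)$ is a union of $\sigma_0$-cells and contains $p_i$, so it contains $X$. Thus $p_j\in K_i$ if and only if $x_j\le w_i$ and $y_j\le b_i$. For $i<m$, first $p_{i+1}\notin K_i$ and then $p_i\notin K_{i+1}$ give
$$y_i\le b_i<y_{i+1},\qquad x_{i+1}\le w_{i+1}<x_i.\tag{7}$$
In particular, the $b_i$ strictly increase and the $w_i$ strictly decrease. So the markers $c_i$ are distinct.

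Points of $X$ differ by less than $\sigma_0$ in each coordinate, and $p_l\in\square(v_l,D\sigma_l)$. Since $\sigma_0\le\sigma_l$ and $D\ge2$, for every $l$ we have
$$\{q:\ x_m\le x(q)\le a_l,\ \ y_1-\sigma_l\le y(q)\le b_l\}\subseteq\square(v_l,2D\sigma_l).\tag{8}$$

*Step 1: for each $j$, at most $2T$ indices $i>j$ satisfy $a_i\ge x_j$.*

Let $I$ be the set of these indices. By (7), for all $i,l\in I$,
$$x_m\le x(c_i)=w_i<x_j\le a_l.$$
Split $I$ into two parts.

- Among the indices with $y(c_i)\ge y_1$, let $l$ be the largest. Each such $i$ satisfies $y_1\le y(c_i)\le b_i\le b_l$.
- Among the indices with $y(c_i)<y_1$, let $l$ be one with the largest scale. By (C3), each such $i$ satisfies $y_1-\sigma_l\le b_i-\sigma_i\le y(c_i)<y_1\le b_l$.

By (8), the markers of each nonempty part lie in the corresponding set $\square(v_l,2D\sigma_l)$. By (C2), each part has at most $T$ indices.

*Step 2: many disjoint near sets.*

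Suppose that $m>t_1$. By Step 1 we can choose indices
$$1=i_0<i_1<\dots<i_{41}<m$$
with $i_r-i_{r-1}\le2T+1$ and $a_{i_r}<x_{i_{r-1}}$ for $1\le r\le41$. By (C4), each $q\in N_{i_r}$ satisfies
$$x_{i_r}\le w_{i_r}<x(q)\le a_{i_r}<x_{i_{r-1}}.\tag{9}$$
So $N_{i_1},\dots,N_{i_{41}}$ are pairwise disjoint, and their union $W\subseteq S$ has $41h$ points.

*Step 3: counting the points of $W$.*

Let $q\in N_i$ with $i\in\{i_1,\dots,i_{41}\}$, and put $g=a_i-w_i$. By (9), $g<\sigma_0$. Using also (C4) and (7), we get
$$x_m<x(q)<x_1,\qquad y_1-\sigma_0\le y(q)\le b_i<y_m.$$

If $y(q)\le y_1$, then $q\in\square(v_1,2D\sigma_1)$ by (8). By (C2), at most $20h$ points of $W$ are of this kind.

If $y(q)>y_1$, we claim that $q\in K_0$. Take any $u_j=\alpha x+\beta y$. By (1), one of the following cases applies.

- If $\alpha\ge0\ge\beta$, then $u_j(q)\le u_j(p_1)$.
- If $\alpha\le0\le\beta$, then $u_j(q)\le u_j(p_m)$.
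- If $\alpha,\beta<0$, then (C4) gives $x(q)-x_i\ge(1-\varepsilon)g$ and $y(q)-y_i\ge-\varepsilon g$. By (2),
$$u_j(q)-u_j(p_i)\le-|\alpha|(1-\varepsilon)g+|\beta|\varepsilon g\le0.$$

Since $K_0$ is saturated and contains $p_1,p_i,p_m$, it contains $q$. So at most $20h$ points of $W$ are of this second kind.

Altogether $41h=|W|\le40h$, a contradiction. ∎

### 3.6 Completing the proof

Order the chosen tests by nonincreasing scale. Let $K_0$ be one of them, of scale $\sigma_0$, and let $X\subseteq K_0$ be isolated by earlier tests. For each $p\in X$, fix an earlier test that meets $X$ exactly in $p$. Classify the points of $X$ by their $\sigma_0$-cell and by the type of this test. At most $(2D+2)^n$ cells occur.

Side tests of type $j$ and scale at least $\sigma_0$ cut out nested subsets of a $\sigma_0$-cell, because each such subset is either empty or determined by a threshold on $u_j$. So a class of side type has at most one point. By Lemma 7, a class of corner type has at most $t_1$ points. Hence
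$$|X|\le t:=(2D+2)^n(n+2nt_1).$$

The constant $t$ does not depend on $s$, so we may take $s=tk$. Lemma 4 then gives a $k$-coloring in which every chosen test contains all colors. Every homothet with at least $As=Atk$ points of $S$ contains a chosen test. This proves Theorem 1 with $\alpha_P=At$. ∎

## 4. Proof of Theorem 2

We realize the tree hypergraph of [13], using the vertex order from the constructions for disks (see [7]).

Fix $m\ge2$. Take the complete $m$-ary rooted tree with $m$ levels, which has $R=1+m+\dots+m^{m-1}$ vertices. The hyperedges are the root-to-leaf paths and the sets of children of the non-leaf vertices. All have size $m$.

Every 2-coloring has a monochromatic hyperedge. Indeed, if each set of children contains both colors, we can follow the color of the root down to a leaf. So it suffices to represent the vertices by points in such a way that each hyperedge is cut out by a homothet of $C$.

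**Normals in convex position.** Put the origin in the interior of $C$, and let $g(z)=\inf\{r>0:z\in rC\}$. At a boundary point $b$ with a unique supporting line, $g$ is differentiable, and that line is $\{z:\nu\cdot z=1\}$ with $\nu=\nabla g(b)$. The body $C$ is the intersection of the corresponding half-planes [14, Theorems 18.8 and 25.1].

Under either hypothesis of the theorem, we can therefore choose $R$ such points $b_1,\dots,b_R$ with distinct gradients $\nu_1,\dots,\nu_R$. Uniqueness of the supporting line gives
$$\nu_j\cdot b_i<1=\nu_i\cdot b_i\qquad(j\ne i).$$
So the $\nu_i$ are the vertices of a convex polygon. Number them in cyclic order. For every nonempty proper interval $I$ of $\{1,\dots,R\}$, there is an affine function $\varphi_I$ that is positive at $\nu_i$ for $i\in I$ and negative at all the other $\nu_i$.

**Representation by affine functions.** Define a list $\mathcal L(v)$ for each tree vertex $v$. It is empty if $v$ is a leaf. If $v$ has children $c_1,\dots,c_m$, it is
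$$c_1,\dots,c_m,\ \mathcal L(c_m),\dots,\mathcal L(c_1).$$
Identify the tree vertices with $1,\dots,R$ by listing the root and then $\mathcal L(\text{root})$.

Each set of children is then an interval. So is the union $I(c_j)$ of the subtrees rooted at $c_j,\dots,c_m$. Put
$$\psi_{c_i}=\sum_{j\le i}\varphi_{I(c_j)}.$$
If $w$ lies in the subtree rooted at $c_i$, then $\varphi_{I(c_j)}(\nu_w)$ is positive for $j\le i$ and negative for $j>i$. Hence
$$\psi_{c_i}(\nu_w)>\psi_{c_l}(\nu_w)\qquad(l\ne i).\tag{10}$$

For a root-to-leaf path $E$, put
$$f_E=\sum_{v\in E\setminus\{\text{root}\}}\theta^{\operatorname{depth}(v)}\psi_v.$$
Let $E,E'$ be two such paths, and let $w\in E\setminus E'$. Applying (10) at the first level where the paths differ shows that $f_E(\nu_w)>f_{E'}(\nu_w)$ for all small $\theta>0$. Fix a $\theta$ that works for all these finitely many triples. We can then choose real numbers $H_w$ such that, for every path $E$,
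$$f_E(\nu_w)>H_w\ \text{ if }w\in E,\qquad f_E(\nu_w)<H_w\ \text{ if }w\notin E.\tag{11}$$
For a set of children $E$, let $f_E$ be a large positive multiple of $\varphi_E$. Then (11) holds for every hyperedge.

**Representation by homothets.** Write $f_E(\nu)=\lambda_E+\tau_E\cdot\nu$. For small $\xi>0$, put
$$p_w=(1+\xi H_w)b_w,\qquad C_E=\xi\tau_E+(1+\xi\lambda_E)C.$$
The points $p_w$ are distinct. We have $p_w\in C_E$ if and only if $g(p_w-\xi\tau_E)\le1+\xi\lambda_E$. By differentiability of $g$ at $b_w$,
$$g(p_w-\xi\tau_E)-(1+\xi\lambda_E)=\xi\bigl(H_w-f_E(\nu_w)\bigr)+o(\xi).$$
By (11), for sufficiently small $\xi$ we have $p_w\in C_E$ exactly when $w\in E$. Thus $m_2(C)>m$. If $C$ is not a polygon, this holds for every $m$. ∎

## 5. What remains open

Our constant $\alpha_P$ depends on the shape of $P$. Theorem 2 shows that it must tend to infinity with the number of sides. We do not know whether it can be bounded in terms of that number alone.

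In the dual problem, one colors homothets of varying sizes rather than points. There, Kovács [11] showed that no finite threshold exists for convex polygons with at least four sides. For triangles, and more generally for octants in $\mathbb R^3$, the best known dual bound is $O(k^{5.09})$ (see [5, 9]). We do not settle whether it is linear.
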